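\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\rb}{\bar\rho}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
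\newcommand{\q}{\mathfrak q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\title{Finite subquotients of the Galois group unramified outside one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime, and let $G_{\Q,p}$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. We prove that every finite group is a subquotient of $G_{\Q,p}$. In particular, every positive integer divides the order of $G_{\Q,p}$. This answers a question of Milne for every odd prime, regular or not; the theorem of Chenevier and Clozel requires two ramified primes. The proof has two parts. First, we construct Galois deformation rings whose degree is prime to $p$, at the cost of auxiliary ramification. Secondly, we remove that ramification by studying the trace formula modulo $p$ along the cyclotomic tower.
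\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $K$ be a number field and $S$ a finite set of places, containing the archimedean ones and those above some prime $p$. The Galois group $G_{K,S}$ of the maximal extension unramified outside $S$ is expected to be very large, but it is hard to exhibit finite quotients of it. In connection with global duality, J.~Milne asked whether its order, as a supernatural number, is divisible by every positive integer, see \cite[Chapter I, \S4]{Mil} and \cite[\S5]{CC}.

G.~Chenevier and L.~Clozel gave a positive answer when $S$ contains the places above \emph{two} primes $p$ and $\ell$, cf.\ \cite{CC}. They prescribe the component at $p$ of an automorphic form and read it off from the associated $\ell$-adic representation. With a single prime only $p$-adic representations are available, and the component at $p$ no longer determines their local behaviour. Even the existence of one non-solvable number field ramified only at $p$, predicted by B.~Gross, was obtained for $p\le 7$ from explicit computations of automorphic forms \cite{Dem,DGV,Die}.

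Our goal is to settle the case of a single odd prime.

\begin{theorem}[Theorem \ref{thm:final}]\label{thm:intro}
Let $p$ be an odd prime and $H$ a finite group. There are number fields $K\subseteq K'$, unramified over $\Q$ outside $p$ and $\infty$, such that $K'/K$ is Galois with group $H$.
\end{theorem}

\begin{corollary}\label{cor:intro}
Let $K$ be a number field, and let $S$ contain the archimedean places and the places above an odd prime. Then every positive integer divides the order of $G_{K,S}$.
\end{corollary}

The corollary follows because $G_{K,S}$ surjects onto an open subgroup of $G_{\Q,p}$. We do not treat $p=2$. Nor do we prove that $\Gal(\Qp/\Q_p)$ injects into $G_{\Q,p}$, whose analogue for two primes is the main theorem of \cite{CC}.

We obtain our fields from automorphic forms on a definite unitary group in $n$ variables over $\Q(\zeta_{p^M})^+$, where $n$ is a large prime and $M$ tends to infinity. To show that one of the associated mod $p$ representations has large image, we take a Hecke operator which vanishes modulo $p$ on all representations with small image. We then prove that its trace is not divisible by $p$.

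The main difficulty is that the terms of the trace formula are essentially class numbers. When $p$ is irregular, the terms that one can readily compute are divisible by $p$. We find a term prime to $p$ indirectly, by means of the following statement on deformation spaces.

\begin{theorem}\label{thm:intro2}
Let $n$ be as in \S\ref{ss:not}, and let $m$ be sufficiently large.
\begin{enumerate}[(i)]
\item \emph{(Proposition \ref{prop:residual})} There is a conjugate self-dual automorphic representation $\rb$ of the Galois group of $\Q(\zeta_{p^m})$ with image $\SL_n(k)$, for a finite field $k$ of characteristic $p$, all of whose ramification is unipotent.
\item \emph{(Theorem \ref{thm:degree})} For a suitable auxiliary level, the number of automorphic lifts of $\rb$ which are Steinberg at $p$, and of prescribed type elsewhere, is prime to $p$.
\end{enumerate}
\end{theorem}

In \S2 we study the trace formula modulo $p$. In \S3 we construct $\rb$ and its local deformation rings. In \S4 we prescribe the reduction modulo $p$ of a global deformation ring, and we deduce that some field of degree $n$ contributes a unit to the trace of an \emph{unramified} Hecke operator. In \S5 we go up the cyclotomic tower and isolate a unit contribution, using unramified Hecke operators at primes of small norm.

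Several ingredients are adapted from earlier work. The use of the trace formula to find class numbers prime to $p$ goes back to Hartung \cite{Har}. Wiles \cite{Wil} combined it with the deformation theory of Galois representations for $\mathrm{GL}_2$, and \S4 follows that strategy. Our auxiliary primes are variants of those of Ramakrishna \cite{Ram}, and the idea of adding them in pairs is due to Khare, Larsen and Ramakrishna \cite{KLR}. The congruence in \S\ref{ss:smith} is an instance of Smith theory, as used by Treumann and Venkatesh \cite{TV}. The power sums of \S\ref{ss:orb} are Drinfeld's functions, cf.\ \cite{Lau}, and Lemma \ref{lem:denominators} is in the spirit of the height bound of \cite{AD}. We use the classification of finite simple groups and the endoscopic classification for unitary groups.

\subsection{Notations and Conventions}\label{ss:not}
\begin{enumerate}
\item We fix an odd prime $p$ and an isomorphism $\Qp\simeq\mathbb C$. Unless a modulus is indicated, $\equiv$ denotes congruence modulo the maximal ideal of $\overline\Z_p$. We write $\chi$ for the $p$-adic cyclotomic character.

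\item We put $E_m=\Q(\zeta_{p^m})$ and $F_m=E_m^+$, for $1\le m\le\infty$. The unique place above $p$ is denoted $v$. A \emph{split place} is a finite place $w$ of $F_m$ which splits in $E_m$, together with a place of $E_m$ above it. Its norm is congruent to $1$ modulo $p^m$.

\item\label{it:char} A character $G_{E_m}\to\Fp^\times$ unramified outside $v$ is a character of the class group, because the cyclotomic units surject onto $\F_p^\times$. For each prime $\ell\ne p$, the norm maps between the $\ell$-parts of the class groups of the $E_m$ are isomorphisms for large $m$, by Washington's theorem \cite{Was}.

\item\label{it:n} We denote by $n$ a large prime such that $n\equiv-1\pmod{4p}$, $n$ does not divide the class number of $E_1$, and $n$ is not of the form $(r^a-1)/(r-1)$ with $r$ a prime power. There are infinitely many such primes. We have $p\nmid n(n-1)$. By quadratic reciprocity $p$ is a square modulo $n$, so $-1$ is not a power of $p$ modulo $n$. A transitive subgroup of $S_n$ either contains $A_n$, or is solvable of order dividing $n(n-1)$, by Burnside's theorem and \cite{Gur}.

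\item We put $\cS=\Z_{(p)}[x_1,\dots,x_n]^{S_n}/(x_1\cdots x_n-1)$ and $P_r=\sum_i x_i^r\in\cS$. We evaluate elements of $\cS$ on the eigenvalues of matrices of determinant $1$.
\end{enumerate}

\section{The trace formula modulo $p$}

In this section $F=F_m$ and $E=E_m$. We attach to each extension $L/E$ of degree $n$ a $p$-integral part $\Theta_L$ of the trace formula. We then study how $\Theta_L$ changes modulo $p$ when we change the test function or the base field.

\subsection{Preliminaries}
Let $G/F$ be the adjoint group of the unitary group of the form $\sum z_i\bar z_i$ on $E^n$. As $n$ is odd, the elements of $G(F)$ lift to the unitary group. For $w\ne v$ the standard lattice defines a hyperspecial subgroup $\cK_w$. At a split place we have $G(F_w)=\mathrm{PGL}_n(F_w)$, and the Satake isomorphism identifies the spherical Hecke algebra over $\Z_{(p)}$ with $\cS$. We denote by $\cI_w$ the Iwahori subgroup and by $\cH_w$ its Hecke algebra over $\Z_{(p)}$. All automorphic representations of $G$ are assumed to be trivial at infinity.

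\begin{definition}
A representation of dimension $n$ of the Galois group of a $p$-adic field is \emph{flagged} if it preserves a complete flag whose graded pieces, starting from the subobject, are $\chi^{(n-1)/2},\dots,\chi^{(1-n)/2}$.
\end{definition}

A flagged representation over $\Qp$ is semistable \cite{PR}. We will use the following known results.

\begin{theorem}\label{thm:known}
Let $\pi$ be an automorphic representation of $G$, and $\Pi$ its base change to $\mathrm{GL}_n(\A_E)$.
\begin{enumerate}[(i)]
\item There is a semisimple conjugate self-dual representation $\rho_\pi\colon G_E\to\SL_n(\Qp)$, unramified above each $w\ne v$ at which $\pi$ is spherical. At split places it matches $\pi$ under the local Langlands correspondence, up to semisimplification.
\item If $\rho_\pi$ is irreducible, then $\Pi$ is cuspidal, its local components are generic, and local-global compatibility, including monodromy, holds at all finite places. Moreover, $\rho_\pi|_{G_{E_v}}$ is flagged if and only if $\Pi_v$ is the Steinberg representation.
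\item Let $\Pi$ be cuspidal, conjugate self-dual and of weight zero, with trivial central character. Suppose that it is Steinberg at $v$ and unramified at the inert places. Then it is the base change of exactly one $\pi$ which is spherical at the inert places. This $\pi$ has multiplicity one. The Steinberg representations at $v$ correspond to each other.
\end{enumerate}
\end{theorem}

For (i) and (ii) see \cite{Lab}, \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}; the last assertion of (ii) follows from compatibility at $v$, genericity and weak admissibility. Part (iii) is the classification of \cite{Mok,KMSW} for simple generic parameters. The weighted fundamental lemma on which that classification rests is the subject of \cite{HD}.

\begin{definition}
Let $\A^v$ denote the finite ad\`eles of $F$ away from $v$. For a test function $f$ on $G(\A^v)$, let $\Theta(f)$ be the trace of $f\otimes f_{\mathrm{EP}}$ on automorphic forms, where $f_{\mathrm{EP}}$ is an Euler--Poincar\'e function on $G(F_v)$.

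We call $f=\bigotimes f_w$ \emph{integral} if $f_w$ is the unit of the spherical algebra outside a finite set of split places, at which $f_w\in\cS$ or $f_w\in\cH_w$. We call it \emph{spherical} if only the first possibility occurs.
\end{definition}

By \cite[\S2]{Kot} we have
\begin{equation}\label{eq:spectral}
\Theta(f)=\sum_\pi \pm\, m(\pi)\tr\pi^v(f),
\end{equation}
where $\pi_v$ is either trivial or Steinberg, and the sign depends only on $\pi_v$. If $\pi_v$ is trivial then $\pi$ is a character, by strong approximation. On the geometric side only classes elliptic at $v$ occur.

Since $n$ is prime, an element $\gamma\in G(F)$ is either trivial, or \emph{reducible} (its characteristic polynomial has two distinct irreducible factors), or of \emph{field type} ($E[\gamma]$ is a field of degree $n$). Let $\gamma$ be of field type and elliptic at $v$. Its centralizer in $G(F)$ is the group of points of a torus $T$, because $\zeta_n\notin E$. If $f$ is bi-invariant under $\cK$, normalized to have volume $1$, then $\gamma$ contributes
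\begin{equation}\label{eq:contribution}
c_\gamma(f)=\sum_{x\in T(F)\backslash G(\A^v)/\cK}\frac{f(x^{-1}\gamma x)}{|T(F)\cap x\cK x^{-1}|}.
\end{equation}

\begin{notation}
We denote by $\Theta_L(f)$ the sum of the $c_\gamma(f)$ over the classes with $E[\gamma]\simeq L$. Local orbital integrals $O_\gamma(f_w)$ of regular elements are normalized by giving volume $1$ to the maximal compact subgroup $T_w^c$ of $T(F_w)$. They lie in $\Z_{(p)}$ when $f_w\in\cS$ or $f_w\in\cH_w$.
\end{notation}

\begin{lemma}\label{lem:integral}
Let $f$ be integral and $w$ split. Then $c_\gamma(f)=c\cdot O_\gamma(f_w)$, where $c\in\Z_{(p)}$ does not depend on $f_w$.
\end{lemma}

\begin{proof}
An element of $E[\gamma]$ whose $p$-th power lies in $E$ lies itself in $E$, since $n$ is a prime larger than $p$. Hence $T(F)$ has no $p$-torsion. The constant $c$ is the sum \eqref{eq:contribution} in which $f_w$ is omitted and the local factor of $G(\A^v)/\cK$ at $w$ is replaced by $T(F_w)/T_w^c$. Its denominators are orders of finite subgroups of $T(F)$.
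\end{proof}

\subsection{Orbital integrals modulo $p$}\label{ss:orb}
In this \S\ we assume that $p^m\nmid n!$. We fix a split place $w$, of norm $q$, and omit it from the notation. The algebra $\cH$ has a basis $T_x$ indexed by $\widetilde W=(\Z^n/\Z)\rtimes S_n$, and $\cH/p^m$ is the group algebra of $\widetilde W$. By Bernstein's description of the centre, for $f\in\cS$ the element $[\cK:\cI]f$ lies in $\cH$ and reduces to $f\cdot\sum_{u\in S_n}u$. An orbital integral is a trace on $\cH$, so modulo $p^m$ it is a class function on $\widetilde W$. Therefore
\begin{equation}\label{eq:bernstein}
n!\,O_\gamma(f)\equiv\sum_{u\in S_n}O_\gamma(f\cdot u)\pmod{p^m}.
\end{equation}

The conjugacy class of $t_\lambda u\in\widetilde W$ is determined by the list of pairs $(l_c,d_c)$. Here $c$ runs over the cycles of $u$, $l_c$ is the length of $c$, and $d_c=\sum_{i\in c}\lambda_i$. We choose a \emph{standard representative} for each list. Its cycles are intervals, ordered by increasing $d_c/l_c$, and on each cycle the $\lambda_i$ differ by at most $1$. For a single cycle with $d_c$ prime to $n$, we take the element normalizing $\cI$.

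\begin{lemma}\label{lem:newton}
Let $x=t_\lambda u$.
\begin{enumerate}[(i)]
\item Suppose that $u$ preserves $\{1,\dots,j\}$, and that $\lambda_i<\lambda_{i'}$ whenever $i\le j<i'$. Then the Newton polygon of every element of $\cI x\cI$ has a vertex at $j$.
\item Let $\gamma$ be regular semisimple, with $F_w[\gamma]$ a product of $t$ fields. If $u$ has fewer than $t$ cycles, then $O_\gamma(T_x)\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The matrix $\wedge^jx$ has a unique entry of minimal valuation, and it is diagonal. The principal minors of an element $h\in\cI$ are units. Hence $\tr\wedge^j(xh)$ has valuation $\lambda_1+\dots+\lambda_j$. The Newton polygon thus meets the Hodge polygon at a vertex of the latter.

(ii) The integral is the sum of the indices $[T^c:T(F_w)\cap g\cI g^{-1}]$, over the $g\in T(F_w)\backslash G(F_w)/\cI$ with $g^{-1}\gamma g\in\cI x\cI$. If such an index is prime to $p$, the lattice chain $\Lambda$ defined by $g$ is stable under $\mu_p^t\subseteq F_w[\gamma]^\times$, hence under the $t$ primitive idempotents. So is $\gamma\Lambda$. The permutation underlying their relative position then preserves a partition into $t$ non-empty parts.
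\end{proof}

\begin{construction}\label{con:hankel}
Fix $1\le s\le n$. Choose positive integers $r_1,\dots,r_s$ and $r'_1,\dots,r'_s$ as follows. The numbers $(r_i+r'_j)/l$, for $l\le n$, all exceed $2$, and two of them with different indices $i$ differ by more than $2$. This can be done with the $r_i,r'_j$ in prescribed residue classes. Put
\[
f^\sph=\det(P_{r_i+r'_j})_{i,j}\in\cS,\qquad
f^\Iw=\sum_{l_1+\dots+l_s=n}\ \sum_{\sigma\in S_s}\mathrm{sgn}(\sigma)\,T_{x(l,\sigma)}\in\cH,
\]
where the $l_i$ are positive and $x(l,\sigma)$ is the standard representative of the list $(l_i,r_i+r'_{\sigma(i)})_i$.
\end{construction}

The following statement will allow us to trade Iwahori level for level one.

\begin{proposition}\label{prop:hankel}
\begin{enumerate}[(i)]
\item Let $\gamma$ be regular semisimple, with $F_w[\gamma]$ a product of $t$ fields. If $t\ne s$ then $O_\gamma(f^\Iw)\equiv0$. If $t=s$ then $O_\gamma(f^\Iw)\equiv O_\gamma(f^\sph)$.
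\item Let $\pi_w=\St_{n_1}(b_1)\times\dots\times\St_{n_t}(b_t)$ be induced from unramified twists of Steinberg representations, the parameters $b_j$ being $p$-adic units. If $t>s$ then $\tr\pi_w(f^\Iw)\equiv0$. If $t=s$ then
\[
\tr\pi_w(f^\Iw)\equiv(-1)^{n-s}\det(b_j^{r_i})\det(b_j^{r'_i}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The first assertion follows from Lemma \ref{lem:newton}, since the Newton polygon of $\gamma$ has at most $t$ slopes. For the second we use \eqref{eq:bernstein}. Up to conjugacy, $f^\sph\cdot u$ is computed by substituting $\sum_c l_cy_c^r$ for $P_r$, where the exponent of $y_c$ records $d_c$. By the Cauchy--Binet formula we obtain
\[
\sum_{C}\ \Big(\prod_{c\in C}l_c\Big)\det(y_c^{r_i})_{c\in C}\,\det(y_c^{r'_i})_{c\in C},
\]
where $C$ runs over the sets of $s$ cycles of $u$. This vanishes if $u$ has fewer than $s$ cycles. If $u$ has more than $s$ cycles, the standard representative of each term forces at least $s+1$ slopes, so it does not contribute to $O_\gamma$. Finally, there are $n!/\prod l_i$ permutations with an ordered list of cycles of lengths $l_1,\dots,l_s$. Hence the permutations with $s$ cycles contribute $n!\,O_\gamma(f^\Iw)$. We conclude because $p^m\nmid n!$.

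(ii) The module $\pi_w^{\cI}$ is induced from a character. Its reduction is induced from the character of $(\Z^n/\Z)\rtimes\prod S_{n_j}$ given by the sign and by $b_j$ on the $j$-th block. An element with $s$ cycles is not conjugate into this subgroup if $t>s$. If $t=s$, its trace is a sum over the length-preserving bijections between cycles and blocks. Summing over $l$ and $\sigma$ gives the formula.
\end{proof}

\begin{lemma}\label{lem:drinfeld}
Let $\gamma\in\mathrm{GL}_n(F_w)$ be semisimple, with unit eigenvalues.
\begin{enumerate}[(i)]
\item If the centralizer of $\gamma$ lies in a proper Levi subgroup, then $O_\gamma(P_n)=0$.
\item If the characteristic polynomial of $\gamma$ has separable reduction, then $O_\gamma(1)=1$. Moreover $O_\gamma(P_n)\equiv n$ if the reduction is irreducible, and $O_\gamma(P_n)=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By descent, we may replace $P_n$ by its constant term on a Levi subgroup with blocks $n_1,n_2$. On its support the valuations of the two determinants are $(n,0)$ or $(0,n)$ modulo $\Z\cdot(n_1,n_2)$. For $\gamma$ they are $(0,0)$.

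(ii) The lattices stable under $\gamma$ form one orbit under its centralizer, whence $O_\gamma(1)=1$. The reducible case follows from (i). In the irreducible case, Lemma \ref{lem:newton}(i) shows that only the $n$-cycles contribute to \eqref{eq:bernstein}. They give $n!$ terms, all conjugate to the standard Coxeter element $u_0$. Now $O_\gamma(T_{u_0})$ counts the flags of $\F_q^n$ generated under $\gamma$ by a line. There are $(q^n-1)/(q-1)\equiv n$ of them.
\end{proof}

\subsection{Congruences in the cyclotomic tower}\label{ss:smith}
Let $M\ge m$ and $\Delta=\Gal(F_M/F)=\Gal(E_M/E)$, a $p$-group. Given a spherical $f$ over $F$, let $f^M$ be the spherical function over $F_M$ whose component at each place above $w$ is the same element $f_w\in\cS$.

\begin{proposition}\label{prop:smith}
Let $\phi$ be a $\Delta$-invariant $\Z$-valued function on the isomorphism classes of extensions of $E_M$ of degree $n$. Then
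\[
\sum_{L'/E_M}\phi(L')\,\Theta_{L'}(f^M)\equiv\sum_{L/E}\phi(LE_M)\,\Theta_L(f).
\]
\end{proposition}

\begin{proof}
We first claim that $f^M$ restricts to $f$ modulo $p$ on $G(\A^v)$. Let $w'$ lie above a split place $w$, and let $U$ be the upper unipotent subgroup. Modulo $p$, the Satake transform at $w'$ is a sum over $U(F_{M,w'})/U(\mathcal O_{w'})$. The fixed points of the decomposition group on this set form $U(F_w)/U(\mathcal O_w)$. So $f^M_{w'}$ restricts to $f_w$ modulo $p$. The number of places $w'$ is a power of $p$, and the claim follows from Fermat's little theorem.

Let $Y_M$ be the set of pairs $(\gamma,x)$, where $\gamma\in G(F_M)$ is of field type and elliptic at $v$, and $x\in G(\A^v_{F_M})/\cK$. The left hand side is the sum of $\phi(E_M[\gamma])f^M(x^{-1}\gamma x)/|A|$ over the $G(F_M)$-orbits in $Y_M$. Here $A$ is the stabilizer, whose order is prime to $p$. Only the $\Delta$-stable orbits matter modulo $p$. We have $Y_M^\Delta=Y_m$. Indeed, Lang's theorem applies at the unramified places $w\neq v$. Also, $\gamma$ is elliptic at $v$ if and only if complex conjugation fixes each place of $E[\gamma]$ above $v$, and this is insensitive to Galois base change of odd degree.

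Next, $H^1(\Delta,G(F_M))$ is trivial. A class in it is trivial at the archimedean places, which split in $F_M$. At a finite place, $H^1(F_w,G)$ injects into $H^2$ of the centre of $\mathrm{SU}_n$, which is killed by $n$, so the class is trivial there too. The Hasse principle for adjoint groups now applies.

By the Schur--Zassenhaus theorem, each $\Delta$-stable orbit therefore contains exactly one $G(F)$-orbit of fixed points. Its stabilizer is $A^\Delta$, and $|A^\Delta|\equiv|A|$. The result follows.
\end{proof}

\section{A residual representation and its local deformations}

We construct a mod $p$ representation with large image, allowing unipotent ramification at auxiliary places. Its local deformation rings may be very singular. We show that they nevertheless admit a system of parameters of multiplicity prime to $p$.

\subsection{Construction of the representation}
Let $\Gamma\subseteq\SL_n(\Fp)$ be a finite irreducible subgroup. Since $n$ is prime, Clifford theory leaves three possibilities:
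\begin{enumerate}[(a)]
\item $\Gamma$ is monomial;
\item $\Gamma$ has an irreducible extraspecial normal subgroup of order $n^3$, and $|\Gamma|\le n^6$;
\item $\Gamma$ has an irreducible quasisimple normal subgroup $\Gamma_0$, and $\Gamma/Z(\Gamma)$ is almost simple.
\end{enumerate}
In cases (a) and (b), $\Gamma$ contains an element with $n$ distinct eigenvalues, and it contains no transvection. Indeed, in case (a) the Jordan blocks of an element of order $p$ have size $1$ or $p$. In case (b) a transvection would centralize the extraspecial group, since no non-trivial element of the latter fixes a subspace of codimension $2$.

\begin{proposition}\label{prop:residual}
Let $w_1$ be a split place of $F_1$. There is an automorphic representation $\pi_0$ of $G/F_1$ such that $\rb_{\pi_0}$ has image $\SL_n(k)$, for a finite field $k$. It is Steinberg at $v$, a twist of Steinberg at $w_1$, Iwahori-spherical at the split places and spherical at the inert places.
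\end{proposition}

\begin{proof}
Call a semisimple $\rb\colon G_{E_1}\to\SL_n(\Fp)$ \emph{admissible} if inertia acts unipotently outside $v$, and the only eigenvalue of Frobenius at $w_1$ is a primitive $n$-th root of unity $\zeta$. Its image $\Gamma$ has no quotient of order $n$, by \S\ref{ss:not}(\ref{it:char}) and (\ref{it:n}). By considering the determinant of a constituent at $w_1$, we see that $\rb$ is irreducible. Moreover $\zeta\in[\Gamma,\Gamma]$.

Suppose that we are in case (c), and let $\Gamma_1=\Gamma_0/Z(\Gamma_0)$. If $\zeta\in\Gamma_0$, then $n$ divides the order of the Schur multiplier of $\Gamma_1$. Otherwise it divides that of a subgroup of $\mathrm{Out}(\Gamma_1)$, whose Sylow $n$-subgroups are then not cyclic. In both cases the classification shows that $\Gamma_1$ is $\mathrm{PSL}_b(r)$ with $n\mid(b,r-1)$, or $\mathrm{PSU}_b(r)$ with $n\mid(b,r+1)$. By the known minimal degrees \cite[\S\S5.3--5.4]{KL}, $b=n$, $r$ is a power of $p$, and the representation is the natural one. The unitary case is excluded by \S\ref{ss:not}(\ref{it:n}). Thus $\Gamma_0=\SL_n(k)$. It has index $n$ in its normalizer, so $\Gamma=\SL_n(k)$.

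It remains to find an admissible $\rb_{\pi_0}$ outside cases (a) and (b). By the Hermite--Minkowski theorem and class field theory, only finitely many admissible representations of these two types are unramified outside $v$ and $w_1$. Choose a finite non-empty set $Q_0$ of split places, of large norm, such that each of them has distinct Frobenius eigenvalues at some place of $Q_0$.

At $w_1$ we take an Euler--Poincar\'e function, twisted by an unramified character of order $n$. At $w\in Q_0$ we take $e_{\mathcal P}-n\,e_{\cK_w}$, where $e$ denotes the idempotent attached to a compact open subgroup and $\mathcal P\subseteq\cK_w$ is the stabilizer of a line modulo $w$. Elsewhere we take the unit. Let $f$ be the product.

Only finitely many classes contribute to $\Theta(f)$. They have finite order and lie in a set independent of $Q_0$. The value of $f_w$ at an element of $\cK_w$ is its number of fixed points on $\mathbb P^{n-1}(\F_q)$, minus $n$. This is asymptotic to $q^{n-1}$ at the identity, and it is $O(q^{n-2})$ on the other classes. Euler--Poincar\'e functions do not vanish at the identity. Hence $\Theta(f)\ne0$ if the norms are large enough.

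Let $\pi_0$ contribute to \eqref{eq:spectral}. Then $\rb_{\pi_0}$ is admissible, so Theorem \ref{thm:known}(ii) applies. The only generic representations with non-zero trace on $e_{\mathcal P}-n\,e_{\cK_w}$ have one Steinberg block of size $2$, the other blocks having size $1$. So at $w\in Q_0$ the representation $\rb_{\pi_0}$ has a repeated Frobenius eigenvalue, and inertia acts trivially or by transvections. In cases (a) and (b) it would be unramified at $Q_0$, contradicting the choice of $Q_0$.
\end{proof}

\begin{notation}
Let $\cG=\SL_n\rtimes\Z/2$, where $\Z/2$ acts by $g\mapsto{}^tg^{-1}$. As $n$ is odd, the pairing which expresses conjugate self-duality is symmetric. Thus $\rb_{\pi_0}$ extends to $\rb\colon G_{F_1}\to\cG(k)$. Deformations of $\rb$ to $\cG$ correspond to conjugate self-dual deformations of $\rb_{\pi_0}$ with trivial determinant.

We put $W=W(k)$ and $\g=\mathfrak{sl}_n(k)$, which is self-dual for the trace form. Each complex conjugation fixes a subspace of $\g$ of dimension $n(n-1)/2$. From now on $F=F_m$ and $E=E_m$, with $m$ large. We still have $\rb(G_E)=\SL_n(k)$. Let $S$ consist of $v$ and the places of $F$ above those where $\pi_0$ is ramified.
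\end{notation}

\subsection{Local deformation rings}
\begin{definition}
Let $R$ be a complete local $W$-algebra. A \emph{regular arc} on $R$ is a local homomorphism $R/p\to k[[t]]$ whose kernel $\p$ is such that $(R/p)_\p$ is regular.
\end{definition}

Let $w\in S\setminus\{v\}$, of norm $q$. Lifts of $\rb|_{G_{F_w}}$ are pairs $(\Phi,\tau)$ with $\Phi\tau\Phi^{-1}=\tau^q$. For large $m$, the residual pair consists of a semisimple $\bar\Phi$ and a unipotent $\bar\tau$ commuting with it. Let $\lambda_w$ be the partition of $n$ given by the multiplicities of the eigenvalues of $\bar\Phi$.

\begin{construction}\label{con:local}
The pairs in $\SL_n^2$ for which $\tau$ is unipotent of Jordan type $\lambda_w$ form a smooth $W$-scheme of relative dimension $\dim\g$. Indeed, it is a torsor under the centralizer over a conjugacy class. We let $R_w$ be the completed local ring of its closure at $(\bar\Phi,\bar\tau)$. It is flat and equidimensional. We obtain a regular arc by deforming $\bar\tau$, inside a Borel subgroup of the centralizer of $\bar\Phi$, to a regular unipotent element of that centralizer.

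At a $\Qp$-point of $R_w$, the eigenvalues of $\Phi$ with a given reduction form a single segment $a,aq,aq^2,\dots$. Hence a lift attached to a generic representation $\pi_w$ is a point of $R_w$ if and only if $\pi_w$ is Iwahori-spherical, with exactly one Steinberg block for each eigenvalue of $\bar\Phi$.
\end{construction}

We turn to the place $v$. Let $K/\Q_p(\zeta_p)$ be finite. By Demushkin's theorem, the maximal pro-$p$ quotient $P$ of $G_K$ has $g=[K:\Q_p]+2$ generators and one relation, which is a finite word. Let $Y$ be the $W$-scheme of tuples $(X_1,\dots,X_g)$ satisfying this relation, together with a stable flag on whose graded pieces they act as in a flagged representation. Let $U$ be the upper unipotent subgroup and $\fu$ its Lie algebra.

\begin{lemma}\label{lem:demushkin}
The scheme $Y$ is a bundle over the flag variety, whose fibre is cut out in $U^g$ by $\dim[U,U]$ equations. Let $y$ be a point of characteristic $p$ at which no superdiagonal entry vanishes for all the $X_i$. Then $Y$ is smooth over $W$ at $y$, and $Y\to\SL_n^g$ is a closed immersion over a neighbourhood of the image of $y$.
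\end{lemma}

\begin{proof}
By Kummer theory, a cocycle $P\to\Z_p(1)$ can take arbitrary values on the generators. Hence the relation defines a map $U^g\to[U,U]$. The cokernel in $\fu$ of its differential at $y$ is $H^2(P,\fu)$, which is the space of coinvariants $\fu_P$ by duality. After extending the residue field, some linear combination of the $X_i-1$ is regular nilpotent. Its bracket maps each graded piece of $\fu$ onto the next one, so $\fu_P=\fu/[\fu,\fu]$. This proves smoothness. The images of the powers of the same nilpotent matrix determine the flag. So the fibre of the proper map $Y\to\SL_n^g$ through $y$ is a reduced point.
\end{proof}

Consider the lifts of $\rb|_{G_{F_v}}$ to $\cG$ which become semistable over $E_v$, with the Hodge--Tate weights of a flagged representation. By \cite[Theorem A]{BG}, they are parametrized by a flat equidimensional ring of relative dimension $\dim\g+[F:\Q]\dim\fu$. We let $R_v$ be the reduced quotient defined by those components all of whose $\Qp$-points are flagged on $G_{E_v}$.

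A lift with the Weil--Deligne representation of $\St_n$ is a point of $R_v$. Indeed, the monodromy remains regular nearby, and the Frobenius eigenvalues are then locally constant because the determinant is fixed. So the nearby points are flagged, and being flagged is a closed condition.

\begin{proposition}\label{prop:arc}
For large $m$, the ring $R_v$ has a regular arc.
\end{proposition}

\begin{proof}
The group $\bar P=\rb(G_{E_v})$ is unipotent. All lifts therefore factor through $P\rtimes\langle c\rangle$, where $K=E_v$ and $c$ is an involution. The element $\rb(c)$ defines a symmetric form on $V=k^n$, and $\bar P$ is stable under adjunction.

There is a $\bar P$-stable isotropic line. If $\bar P\ne1$, take a line in $V^{\bar P}\cap(V^{\bar P})^\perp$, which is non-zero because $(V^{\bar P})^\perp$ is a non-zero submodule. If $\bar P=1$, use that a form in at least three variables over $k$ is isotropic. By induction there is a stable self-dual flag over $k$. So we may assume that $\bar P\subseteq U(k)$ and that $\rb(c)$ normalizes $U$. It permutes the simple roots without fixed points, since $n$ is odd.

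Choose $X\in\fu/[\fu,\fu]$ with $cX=-X$ and all coordinates non-zero. Let $\kappa$ be the Kummer character of $p$ over $E_{\infty,v}$; it is non-zero, and $c$ acts on it by $-1$. The cocycle $t\kappa X$ deforms $\rb|_{G_{F_{\infty,v}}}$ modulo $[U,U](tk[t])$. The group $G_{F_{\infty,v}}$ has $p$-cohomological dimension $1$, so we can lift through the remaining layers of $U(tk[t])$. We obtain a homomorphism $\rho_t$ to $\cG(k[t])$ with finite image. For large $m$ it extends to $G_{F_v}$ and lifts $\rb$. After conjugation $\rho_t(c)=\rb(c)$. Over $k(t)$ its restriction to $P$ satisfies the hypothesis of Lemma \ref{lem:demushkin}.

Let $\widehat Y$ be the image of $Y$ in the spectrum of the universal lifting ring of $\rb|_P$. At the generic point of our arc, $\widehat Y$ is regular and $p$ is a regular parameter. Fix an involution in $\cG(W)$ lifting $\rb(c)$. Together with $c$ it defines an involution of $\widehat Y$ fixing the arc. As $p$ is odd, the fixed locus has the same two properties. The involutions lifting $\rb(c)$ form one smooth orbit. So these properties also hold for the scheme $\widehat Y_v$ of all lifts of $\rb|_{G_{F_v}}$ whose restriction lies in $\widehat Y$.

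Let $C$ be the component of $\widehat Y_v$ through the arc. It is flat, and its $\Qp$-points are flagged, hence semistable. At a general such point the tangent space contains $Z^1(G_{F_v},\fu)+B^1(G_{F_v},\mathfrak{sl}_n)$. By the local Euler characteristic formula, this space has dimension
\[
\dim\g+[F:\Q]\dim\fu+h^2(\fu)-h^0(\mathfrak{sl}_n/\fu).
\]
Here $h^0(\mathfrak{sl}_n/\fu)=(n-1)/2=h^2(\fu/[\fu,\fu])\le h^2(\fu)$. So $C$ is a component of the semistable ring, hence of $R_v$. As $\mathrm{Spec}\,R_v\subseteq\widehat Y_v$, our arc is regular on $R_v$.
\end{proof}

\subsection{A system of parameters}
For $w\in S$ write $R_w$ as a power series ring over a versal ring $Z_w$, whose tangent space injects into $H^1(G_{F_w},\g)$. The ring $Z=\widehat\bigotimes_{w\in S}Z_w$ is flat over $W$ and equidimensional of relative dimension
\[
D=\sum_{w\in S}h^0(G_{F_w},\g)+[F:\Q]\,\frac{n(n-1)}2 .
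\]
The product of our arcs is a regular arc on $Z$, by the Jacobian criterion over the perfect field $k$.

\begin{lemma}\label{lem:parameters}
The ring $\bar Z=Z/p$ has a system of parameters $h=(h_1,\dots,h_D)$ whose Hilbert--Samuel multiplicity $e(h;\bar Z)$ is prime to $p$.
\end{lemma}

\begin{proof}
Let $\p$ be the kernel of the arc. If it is maximal, then $\bar Z$ is regular and the claim is clear. Otherwise, prime avoidance provides $h'=(h_1,\dots,h_{D-1})$ in $\p$ which generate $\p\bar Z_\p$ and have a quotient of dimension $1$. Let $\p=\p_1,\dots,\p_a$ be its minimal primes. For a parameter $y$ of this quotient, the associativity formula gives
\[
e(h',y;\bar Z)=\sum_ie(h';\bar Z_{\p_i})\,\mathrm{length}\,\bar Z/(\p_i,y).
\]
The first coefficient is $1$. The normalization of $\bar Z/\p$ is a discrete valuation ring inside $k[[t]]$, so it has residue field $k$. Let $\varpi$ be a uniformizer. In the product of the fraction fields of the $\bar Z/\p_i$, write $(\varpi,1,\dots,1)=y_1/y_2$, with $y_1,y_2$ parameters. Then $e(h',y_1;\bar Z)-e(h',y_2;\bar Z)=1$, and one of the two systems works.
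\end{proof}

\section{Deformation rings of degree prime to $p$}

We now realize $\bar Z/(h)$ as the reduction of a global deformation ring. Its points are automorphic, and counting them gives a trace prime to $p$.

\subsection{Auxiliary places}
Fix $\Phi_0=(1+\nu)\oplus\Phi'\in\SL_n(k)$. Here $\nu$ is a non-zero nilpotent matrix of size $2$, regarded also as an element of $\g$, and $\Phi'\in\SL_{n-2}(k)$ has irreducible characteristic polynomial.

\begin{definition}
A split place $w\notin S$, of norm $q$, is \emph{nice} if $\rb(\Fr_w)$ is conjugate to $\Phi_0$. By Hensel's lemma a local lift at $w$ splits as $V\oplus V'$, with $V$ of rank $2$. The lift is \emph{nice} if $V'$ is unramified and, in some basis of $V$, an arithmetic Frobenius and a generator of tame inertia act by
\[
\begin{pmatrix}qa&1\\0&a\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\]
\end{definition}

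This is a formally smooth deformation condition. Its tangent space is spanned by the ramified class $\tau\mapsto\nu$ and by the unramified classes $\xi$ with $\tr(\nu\,\xi(\Fr_w))=0$. It has dimension $h^0(G_{F_w},\g)$. The last sentence of Construction \ref{con:local} holds for it as well.

\begin{notation}
For a finite set $Q$ of nice places, let $R_Q$ represent the deformations of $\rb|_{G_F}$ which are unramified outside $S\cup Q$, nice at $Q$, and factor through $R_w$ at $w\in S$. We say that they have \emph{level $Q$}. For $w$ nice and $\eta\in H^1(G_F,\g(1))$ unramified at $w$, we put $\psi_w(\eta)=\tr(\nu\,\eta(\Fr_w))$.
\end{notation}

\begin{lemma}\label{lem:chebotarev}
\begin{enumerate}[(i)]
\item If $B$ is an Artinian quotient of $R_Q/p$, then $G_E$ surjects onto $\SL_n(B)$.
\item Let $\rho_1,\dots,\rho_a$ be lifts of $\rb$ to Artinian $k$-algebras, and let $g\in G_E$ satisfy $\rb(g)=\Phi_0$. Let $\psi$ be a linear form on a finite-dimensional subspace of $H^1(G_F,\g(1))$. Then infinitely many nice places $w$ satisfy $\rho_i(\Fr_w)=\rho_i(g)$ for all $i$, and $\psi_w=\psi$.
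\end{enumerate}
\end{lemma}

\begin{proof}
As $p\nmid n$, the $\F_p[\SL_n(k)]$-module $\g$ is simple with endomorphism ring $k$, and $H^1(\SL_n(k),\g)=0$, see \cite{CPS}. The module $\g(1)$ is the twist of $\g$ by the quadratic character of $E/F$, so it is not isomorphic to $\g$. It follows that $s$ independent classes in $H^1(G_F,\g)$ map $\ker\rb$ onto $\g^s$. This proves (i) modulo $\m_B^2$. The kernel of $\SL_n(B)\to\SL_n(B/\m_B^2)$ is generated by commutators of elements congruent to $1$, and (i) follows by Frattini's argument.

The kernel of the map from the image of $(\rho_i)_i$ to that of $\rb$ has all its chief factors isomorphic to $\g$. Hence the image of $(\rho_i)_i$ has no $H^1$ with values in $\g(1)$. So $s$ independent classes in $H^1(G_F,\g(1))$ map $\bigcap\ker\rho_i$ onto $\g(1)^s$. We modify $g$ by an element of this kernel and apply Chebotarev's theorem.
\end{proof}

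By (ii), we may and do assume that $Q$ is so large that no non-zero class of $H^1(G_{F,S\cup Q},\g(1))$ is locally trivial at $S\cup Q$. Then a class of $H^2(G_{F,S\cup Q},\g)$ which is locally trivial is zero. Both properties persist when $Q$ grows.

\begin{construction}\label{con:obstruction}
Let $\mathrm{Sel}_Q$ be the Selmer group of $\g$ with the zero condition at $S$ and the nice condition at $Q$. Let $H_Q$ be the linear dual of the dual Selmer group. The Greenberg--Wiles formula gives
\begin{equation}\label{eq:GW}
\dim H_Q=D+\dim\mathrm{Sel}_Q .
\end{equation}
Let $A'\to A$ be a small extension, with kernel $k\epsilon$, and let $\rho_A$ have level $Q$. Suppose given lifts to $A'$ of its restrictions at $S$. Then $\rho_A$ has some lift to $A'$. Comparing it with the local conditions gives, by Poitou--Tate duality, an obstruction $o\in H_Q$. It vanishes if and only if some lift is nice at $Q$ and has the given restrictions at $S$, up to conjugacy.

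Suppose that $A'$ is a $k$-algebra, and let $w\notin Q$ satisfy $\rho_A(\Fr_w)=\Phi_0$. Allow in addition a suitable generator of inertia at $w$ to act by $1+\epsilon b\nu$, for a fixed $b\in k$, with no condition on Frobenius. The dual Selmer group does not change, and the obstruction becomes
\begin{equation}\label{eq:obstruction}
o+b\,\psi_w\in H_Q .
\end{equation}
For such a local lift, write $\tr^2/\det-4=\epsilon\,\delta_w$ for the value of this expression on $\Fr_w|_V$. The function $\delta_w$ is affine in the lift, and it takes every value in $k$ on unramified lifts. A lift is nice exactly when $\delta_w=0$.
\end{construction}

\subsection{Prescribing the special fibre}
\begin{proposition}\label{prop:globalize}
Let $A$ be an Artinian quotient of $\bar Z$. For some $Q$, there is a deformation $\rho_A$ of level $Q$ whose restrictions at $S$ are those given by $Z\to A$. The induced map $R_Q\to A$ is surjective.
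\end{proposition}

\begin{proof}
Surjectivity holds because the tangent space of $A$ injects into $\bigoplus_SH^1(G_{F_w},\g)$. For existence we argue by induction on the length. Let $A'\to A$ be a small extension of quotients of $\bar Z$, suppose $\rho_A$ constructed, and let $o$ be the obstruction. All new places below are chosen with $\rho_A(\Fr)=\Phi_0$, as Lemma \ref{lem:chebotarev} permits.

Choose distinct places $w_a$, indexed by $a\in k$, with $\psi_{w_a}=-o$. By \eqref{eq:obstruction} there are lifts $\rho_a$ to $A'$ which satisfy the required conditions at $S\cup Q$, have inertia $1+\epsilon\nu$ at $w_a$, and are unramified elsewhere. Put $s_a=\delta_{w_a}(\rho_a)$.

Consider now the lifting problem in which we require in addition, for every $a$, that the lift be unramified at $w_a$ with $\delta_{w_a}=-s_a$. Its obstruction $\tilde o$ is a linear form on a larger dual Selmer group. The place $w_a$ ramifies in $\rho_a$ and in no other $\rho_{a'}$. Hence the image of $\ker\rho_A$ under $(\rho_a)_a$ is all of $\prod_{a\in k}\g$. By Lemma \ref{lem:chebotarev}, there is a further place $w$ with
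\[
\psi_w=-\tilde o,\qquad\delta_w(\rho_a)=-a\quad\text{for all }a\in k .
\]
We obtain a solution $\rho_*$ of the second problem, with inertia $1+\epsilon\nu$ at $w$.

Take $a=\delta_w(\rho_*)$. The lifts of $\rho_A$ form an affine space over $k$, and $p$ is odd, so we may form the midpoint of $\rho_a$ and $\rho_*$. It satisfies $\delta_{w_a}=\delta_w=0$. It thus has level $Q\cup\{w_a,w\}$ and the required restrictions at $S$.
\end{proof}

\begin{proposition}\label{prop:prescribe}
Let $A=\bar Z/(h)$. There are a set $Q$, disjoint from any given finite set of places, and a surjection $Z\to R_Q$ which induces $R_Q/p\simeq A$. Its kernel is generated by $D$ elements.
\end{proposition}

\begin{proof}
Start from Proposition \ref{prop:globalize}. By versality, $Z\to A$ lifts to a map $Z\to R_Q$ giving the local restrictions. It is surjective if and only if $\mathrm{Sel}_Q=0$. Let $\mathfrak a=\ker(R_Q\to A)$ and $B_Q=R_Q/(p,\m\mathfrak a)$. We show that if $B_Q\ne A$, then adding one place decreases its length. By Nakayama's lemma, this will give $R_Q/p=A$.

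Put $I=(h)\subseteq\bar Z$. A lift of $\bar Z\to A$ to a small extension of $k$-algebras gives a linear form on $I/\m I$, and its obstruction is the value on this form of a linear map
\[
o\colon(I/\m I)^\vee\to H_Q .
\]
The source has dimension $D$. Let $A'$ be a quotient of $B_Q$ which is a small extension of $A$. We claim that $o$ is not surjective. If $\mathrm{Sel}_Q\ne0$, this follows from \eqref{eq:GW}. Otherwise $\dim H_Q=D$, and the surjection $\bar Z\to A'$ gives a non-zero element of $\ker o$.

By Lemma \ref{lem:chebotarev}, choose $w$ with $\rho_A(\Fr_w)=\Phi_0$, $\delta_w(\rho_{A'})\ne0$ and $\psi_w\notin\mathrm{im}(o)$. By \eqref{eq:obstruction}, every lift of $\rho_A$ of level $Q\cup\{w\}$ to a small extension of $k$-algebras has $b=0$, that is, it is unramified at $w$. So $B_{Q\cup\{w\}}$ is a quotient of $B_Q$. It is a proper quotient, because $\rho_{A'}$ is not nice at $w$.

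Assume now that $R_Q/p=A$. Then $Z\to R_Q$ is surjective and $\mathrm{Sel}_Q=0$. Let $J$ be the kernel. A non-zero linear form on $J/\m J$ defines a small extension $Z'\to R_Q$, with $Z'$ a quotient of $Z$. If its obstruction vanished, we would obtain a map $R_Q\to Z'$ giving the tautological local deformations. Two maps $Z\to Z'$ which agree in $R_Q$ and give the same local deformations are equal, since the tangent space of $Z$ injects into $\bigoplus_SH^1(G_{F_w},\g)$. So $Z\to Z'$ would factor through $R_Q$, which is absurd. Hence $\dim J/\m J\le\dim H_Q=D$.
\end{proof}

\subsection{Automorphy}
The usual ordinary automorphy lifting theorems assume that $\zeta_p\notin E$. For this reason we verify directly the inputs of Taylor's patching argument \cite{Tay}, see also \cite{Th1}.

\begin{proposition}\label{prop:lifting}
Let $\rho$ be a $\Qp$-point of $R_Q$. Then $\rho|_{G_E}$ is attached to a cuspidal conjugate self-dual representation of weight zero.
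\end{proposition}

\begin{proof}
By solvable base change and descent, we may replace $F$ by a solvable totally real Galois extension $F'$, and $E$ by $E'=EF'$. The group $\SL_n(k)$ is perfect, so the residual image does not change. We arrange that the places above $S\cup Q$ split in $E'$, that $\rb$ is trivial at them, and that the local degrees above $p$ exceed $n^2$. Let $\mathcal O$ be a large finite extension of $W$, with uniformizer $\varpi$.

\emph{Automorphic forms.} Let $G'$ be the adjoint definite unitary group attached to a division algebra of degree $n$ over $E'$, ramified exactly above $p$, which is quasi-split at the other finite places. It exists because $n$ is odd. We use $\mathcal O$-valued forms invariant under the compact group $G'(F'\otimes\Q_p)$, localized at $\rb$. They correspond to cuspidal representations which are Steinberg above $p$, cf.\ \cite[\S3.3]{CHT}. In particular their Galois representations are flagged, and the base change of $\pi_0$ gives a non-zero form of Iwahori level. As in Lemma \ref{lem:integral}, $G'(F')$ has no element of order $p$. So, without any auxiliary level, these spaces commute with reduction modulo $\varpi$ and are free over the group rings of diamond operators.

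\emph{Taylor--Wiles places.} Let $N\ge1$. As in Lemma \ref{lem:chebotarev}, a non-zero class $\eta\in H^1(G_{F'},\g(1)\otimes_k\Fp)$ has non-zero restriction to $\ker\rb\cap G_{E'(\zeta_{p^N})}$, and its values there span. We can therefore find $g\in G_{E'(\zeta_{p^N})}$ such that $\rb(g)$ has distinct eigenvalues and $\eta(g)$ is non-zero in the coinvariants of $g$. Thus Taylor--Wiles sets of every depth exist. Moreover $H^0(G_{F'},\g(1))=0$.

\emph{Local rings above $p$.} We use the image of $Y$ in the lifting ring of the trivial representation. The locus excluded in Lemma \ref{lem:demushkin} has codimension $g>n^2$ in $U^g$. So, along its special fibre, $Y$ is a flat and normal local complete intersection, of relative dimension $\dim\g+[K:\Q_p]\dim\fu$. Its base change to the lifting ring is normal. It is also connected, being proper with closed fibre the flag variety. Hence its image is irreducible, and this remains true after enlarging $\mathcal O$.

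\emph{The other local rings.} At the remaining places above $S\cup Q$ we use two conditions. In the first, inertia is unipotent. In the second, its eigenvalues are given by $n$ distinct characters of $p$-power order with trivial product. The two rings agree modulo $\varpi$. The second is geometrically irreducible, and in the first each generic point of the special fibre lies on a unique component. See \cite[Proposition 3.1]{Tay}, and \cite[\S3.3.3]{Th2} for small $p$. Fixing the determinant is harmless since $p\nmid n$.

Patching now produces two maximal Cohen--Macaulay modules, over the two patched rings, which are isomorphic modulo $\varpi$ and non-zero. The second has full support, by irreducibility. So the first has full support modulo $\varpi$, hence full support. Thus $\rho|_{G_{E'}}$ is automorphic.
\end{proof}

\begin{theorem}\label{thm:degree}
Let $Q$ be as in Proposition \ref{prop:prescribe}. Consider the automorphic representations $\pi$ of $G$ with $\rb_\pi\simeq\rb|_{G_E}$ such that:
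\begin{enumerate}[(i)]
\item $\pi$ is Steinberg at $v$ and spherical outside $S\cup Q$;
\item at each other place of $S\cup Q$, it is Iwahori-spherical, with one Steinberg block for each eigenvalue of $\rb(\Fr_w)$.
\end{enumerate}
Their number, counted with multiplicity, is $e(h;\bar Z)$. In particular it is prime to $p$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:known} and Proposition \ref{prop:lifting}, this is the number of $\Qp$-points of the finite $W$-algebra $R_Q$. The tangent space at such a point lies in the geometric adjoint Selmer group. The latter equals the Bloch--Kato Selmer group, because the local components are generic. By \cite[Theorem A]{NT}, the adjoint Bloch--Kato Selmer group of a regular algebraic, conjugate self-dual cuspidal representation with a Steinberg component vanishes. So $R_Q[1/p]$ is \'etale, and our number is the rank of $R_Q$ over $W$.

Let $y=(y_1,\dots,y_D)$ generate $\ker(Z\to R_Q)$. Since $(y,p)=(h,p)$ and $Z$ is flat, we have
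\[
e(h;\bar Z)=e(y,p;Z)=\sum_\p e(y;Z_\p)\,e(p;Z/\p).
\]
The sum is over the minimal primes of $(y)$. They have dimension $1$ and height $D$, and they do not contain $p$. For each of them $y$ generates $\p Z_\p$, so $e(y;Z_\p)=1$. The sum is therefore the rank of $R_Q$.
\end{proof}

\subsection{A unit term in the trace formula}
\begin{proposition}\label{prop:seed}
Let $\Sigma$ be a finite set of split places outside $S$, and let $\Psi\in\cS$ satisfy $\Psi(\rb(\Fr_w))\ne0$ for $w\in\Sigma$. There are a spherical $f$ and an extension $L/E$ of degree $n$ such that
\[
\Theta_L(f)\not\equiv0,\qquad f(1)=0,\qquad f_w=\Psi\quad\text{for }w\in\Sigma .
\]
\end{proposition}

\begin{proof}
Take $Q$ disjoint from $\Sigma$. For $w\in S\cup Q$ other than $v$, let $b_1,\dots,b_s$ be the distinct eigenvalues of $\rb(\Fr_w)$. Apply Construction \ref{con:hankel} with $r_i$ and $r'_i$ congruent to $i$ modulo the orders of the $b_j$. The determinants of Proposition \ref{prop:hankel}(ii) are then non-zero, by Vandermonde's formula. Above $w_1$ we have $s=1$, and we take instead $r_1+r_1'\equiv1\pmod n$. There $f_w^\Iw$ is supported on elements generating a field of degree $n$, and $f^\sph_w(1)=0$.

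Only finitely many $\pi$ of the relevant level occur in \eqref{eq:spectral}. By Chebotarev's theorem there is a $\overline\Z_p$-combination $e$ of spherical operators, at further split places, which acts on $\pi$ by $1$ modulo the maximal ideal if $\rb_\pi\simeq\rb|_{G_E}$, and by $0$ otherwise. Put
\[
f'=e\cdot\prod_wf_w^\Iw\cdot\prod_{w\in\Sigma}\Psi .
\]
All local traces are $p$-integral. By Proposition \ref{prop:hankel}(ii), only the $\pi$ counted in Theorem \ref{thm:degree} contribute to $\Theta(f')$ modulo the maximal ideal, and each contributes the same unit. Hence $\Theta(f')\not\equiv0$. By linearity, we may replace $e$ by a single spherical function.

Only elements of field type contribute to $\Theta(f')$. So $\Theta_L(f')\not\equiv0$ for some $L$. By Lemma \ref{lem:integral} and Proposition \ref{prop:hankel}(i), at each of our places $L\otimes_EF_w$ is a product of exactly $s$ fields. By the same two statements, replacing each $f^\Iw_w$ by $f^\sph_w$ does not change $\Theta_L$ modulo $p$.
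\end{proof}

\section{Removing the auxiliary ramification}

The function $f$ of Proposition \ref{prop:seed} has level one. However, $\Theta_L(f)$ is only a part of its trace, and the other parts may cancel it. Over $F_M$, for large $M$, we separate these parts by Hecke operators at primes too small to create new conjugacy classes. In this section $d=[E_M:\Q]$, and constants do not depend on $M$.

\subsection{Cyclotomic numbers of bounded size}
For $x\in E_M$, let $\|x\|^2$ be the mean of the squares of the absolute values of its conjugates. We have $\|x\|^2\ge|N_{E_M/\Q}(x)|^{2/d}$. Fix an integer $B$, and let $\mathcal B_M$ be the set of algebraic integers of $E_M$ with $\|x\|\le B$.

\begin{lemma}\label{lem:count}
We have $|\mathcal B_M|\le d^{O(1)}$.
\end{lemma}

\begin{proof}
Write $x=\sum_{0\le i<p^{M-1}}\zeta_{p^M}^i\,x_i$, with $x_i$ integers of $E_1$. The terms are orthogonal. So at most $B^2$ of the $x_i$ are non-zero, and they lie in a fixed finite set.
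\end{proof}

\begin{definition}
A prime of $E_M$ is \emph{small} if it lies above a totally split rational prime less than $\exp(\sqrt d)$.
\end{definition}

\begin{lemma}\label{lem:denominators}
Fix $C>0$ and let $M$ be large. Let $\mathfrak b$ be a product of at most $C\log d$ small primes, with repetitions allowed. If $x\in\mathfrak b^{-1}$ and $\|x\|\le B$, then $x\in\mathcal B_M$.
\end{lemma}

\begin{proof}
Let $s=\lceil C\log d\rceil$, and let $j$ be minimal with $p^j\ge(2B^2+1)s$. Then $2j\le M$. Let $\xi$ be an isomorphism from $H=\Gal(E_M/E_{M-j})$ to $\mu_{p^j}\subseteq E_{M-j}$, and put
\[
x_i=p^{-j}\sum_{\sigma\in H}\xi(\sigma)^{-i}\sigma(x),\qquad0\le i<p^j .
\]
These elements are orthogonal, with sum $x$. They are integral at $p$, because the integers of $E_M$ have a basis of eigenvectors over those of $E_{M-j}$. Their denominators divide $\prod_\sigma\sigma(\mathfrak b)$, whose norm is $\exp(o(d))$. So $\|x_i\|^2\ge1/2$ whenever $x_i\ne0$, and at most $2B^2$ of the $x_i$ are non-zero. Hence $s$ consecutive ones vanish.

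Let $\q$ divide $\mathfrak b$. At most $s$ of the $\sigma(x)$ are non-integral at $\q$. Modulo the local ring at $\q$, the $s$ vanishing relations form a Vandermonde system in these elements. The $\xi(\sigma)$ are distinct modulo $\q$, so all $\sigma(x)$ are integral at $\q$.
\end{proof}

\subsection{Isolating a unit term}
\begin{lemma}\label{lem:fields}
Let $L,L'$ be non-isomorphic extensions of $E$ of degree $n$. Some element of $G_{E_\infty}$ acts as an $n$-cycle on the embeddings of exactly one of them.
\end{lemma}

\begin{proof}
By \S\ref{ss:not}(\ref{it:n}), the Galois group of the compositum of their Galois closures has no composition factor $\Z/p$. It is therefore the image of $G_{E_\infty}$. Let $C$ be the set of its elements which act as $n$-cycles for $L$. The stabilizer of $C$ under left translation is a normal subgroup containing the kernel of the action. If it were larger it would be transitive, so it would contain some $g\in C$. This is impossible, since $g^{-1}\in C$ and $1\notin C$. So $C$ determines the Galois closure of $L$. It determines $L$, because in our groups all subgroups of index $n$ are conjugate.
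\end{proof}

\begin{theorem}\label{thm:ascent}
Let $f$ be spherical over $F$, with $f(1)=0$ and $\Theta_L(f)\not\equiv0$ for some $L$. For large $M$ there is a spherical $\varphi$ over $F_M$, concentrated at places where $f^M$ is the unit, such that $\Theta(f^M\varphi)\not\equiv0$.
\end{theorem}

\begin{proof}
\emph{Step 1: few fields contribute.} For $\gamma\in G(F_M)$, let $\gamma_i$ be the eigenvalues of a unitary lift and $a_i$ their elementary symmetric functions. Consider the invariants
\begin{equation}\label{eq:invariants}
a_i^n/a_n^i\quad(0<i<n),\qquad\prod_{i\ne j}(1-\gamma_i/\gamma_j).
\end{equation}
They are integral polynomials in the ratios $\gamma_i/\gamma_j$, which have absolute value $1$ at every archimedean place. Suppose that $\gamma$ contributes to $\Theta(f^M)$. The ratios are then units at $v$ and wherever $f^M$ is the unit, and their valuations are bounded elsewhere. So there are constants $N_0$ and $B$ such that $N_0$ times each invariant lies in $\mathcal B_M$.

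If $\gamma$ is of field type and some $a_i$ with $0<i<n$ is non-zero, the invariants determine $E_M[\gamma]$ up to a bounded number of possibilities. Otherwise $E_M[\gamma]=E_M(a^{1/n})$, where $a\bar a=1$ and the valuations of $a$ are divisible by $n$ outside a bounded number of places. There are boundedly many such fields, since the units with $u\bar u=1$ are roots of unity and the $n$-part of the class group is bounded. By Lemma \ref{lem:count}, only $d^{O(1)}$ fields $L'$ have $\Theta_{L'}(f^M)\ne0$.

\emph{Step 2: the small primes.} Let $L=L_1,\dots,L_t$ be the fields contributing to $\Theta(f)$. Let $g_1\in G_{E_\infty}$ act as an $n$-cycle for $L$. For $i>1$, let $g_i$ separate $L$ from $L_i$ as in Lemma \ref{lem:fields}. Let $\widetilde L$ be the compositum of the Galois closures of the $L_i$.

We use the Siegel--Walfisz theorem for a fixed number field \cite{Mit}: the primes of norm at most $x$ are equidistributed in ray classes, uniformly for moduli of norm at most a fixed power of $\log x$. We apply it to the abelian extension $\widetilde LE_M/\widetilde L^{g_i}$, with $x=\exp(\sqrt d)$. It gives at least $\exp(\sqrt d)/d^{O(1)}$ primes of $E$, of degree one and norm less than $x$, with Frobenius $g_i$ in $\widetilde LE_M$. Only $d^{O(1)}$ rational primes divide $N_0$, divide the norm of a non-zero element of $\mathcal B_M$, or lie below a place where $f$ is not the unit. Avoiding these, choose one prime for each $i$, with distinct residue characteristics. Let $\mathcal Q$ be the set of all primes of $E_M$ above them. It is stable under $\Delta$ and consists of small primes.

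\emph{Step 3: separation.} For $L'/E_M$ of degree $n$, let $y(L')\in\{0,1\}^{\mathcal Q}$ record which primes are inert in $L'$. Put
\[
\mu(y)=\sum_{y(L')=y}\Theta_{L'}(f^M).
\]
The vector $y_0=y(LE_M)$ is $\Delta$-invariant, and it differs from $y(L_iE_M)$ for $i>1$. By Proposition \ref{prop:smith},
\[
\mu(y_0)\equiv\Theta_L(f)\not\equiv0 .
\]
Choose $\q_*$ with $y_0(\q_*)=1$, and let $\mathcal Y$ be the set of $y$ with $\mu(y)\not\equiv0$ and $y(\q_*)=1$. It is non-empty, of size $d^{O(1)}$. As long as it has more than one element, choose a coordinate which is not constant on it and retain the smaller part. We find $y_1\in\mathcal Y$ and a set $J\ni\q_*$ of $O(\log d)$ primes, such that $y_1$ is the only $y$ with $\mu(y)\not\equiv0$ and $y|_J=y_1|_J$.

For $\q\in J$ put $\varphi_\q=P_n/n$ if $y_1(\q)=1$, and $\varphi_\q=1-P_n/n$ otherwise.

\emph{Step 4: evaluation.} Let $\gamma$ contribute to $\Theta(f^M\varphi)$. After multiplication by $N_0$, its invariants \eqref{eq:invariants} have denominators dividing a fixed power of $\prod_{\q\in J}\q\bar\q$. By Lemma \ref{lem:denominators} they lie in $\mathcal B_M$. So at each $\q\in J$ all eigenvalues of $\gamma$ have the same valuation. The valuation of the determinant is divisible by $n$ on the support of $\varphi_\q$, so we may scale the eigenvalues to be units.

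The identity does not contribute, since $f^M(1)=0$; indeed, this holds in our application because above $w_1$ the function is a power sum of degree prime to $n$. Reducible elements do not contribute, by Lemma \ref{lem:drinfeld}(i) at $\q_*$. If $\gamma$ is of field type, its last invariant is non-zero, hence a unit at $\q\in J$ by Step 2. Lemmas \ref{lem:integral} and \ref{lem:drinfeld}(ii) now show that $c_\gamma(f^M\varphi)\equiv c_\gamma(f^M)$ if $y(E_M[\gamma])$ agrees with $y_1$ on $J$, and that $c_\gamma(f^M\varphi)\equiv0$ otherwise. The same applies to every $\gamma$ of field type contributing to $\Theta(f^M)$. Therefore $\Theta(f^M\varphi)\equiv\mu(y_1)\not\equiv0$.
\end{proof}

In Theorem \ref{thm:ascent} and Proposition \ref{prop:seed}, the condition $f(1)=0$ is meant in the strong sense that some component $f_w$ is a power sum $P_r$ with $n\nmid r$. This is what the proof of Proposition \ref{prop:seed} provides, and it implies $f^M(1)=0$ for every $M$.

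\subsection{Main results}
\begin{theorem}\label{thm:final}
Let $p$ be an odd prime and $r\ge5$. Let $n$ be as in \S\ref{ss:not}, and large in terms of $p$ and $r$. For every sufficiently large $M$, there is an irreducible representation $G_{E_M}\to\SL_n(\Fp)$, unramified outside $p$, whose image has $A_r$ as a subquotient. Consequently, every finite group is a subquotient of $G_{\Q,p}$.
\end{theorem}

\begin{proof}
Put
\[
\Psi=\prod_{\emptyset\ne I\subsetneq\{1,\dots,n\}}\Big(1-\prod_{i\in I}x_i\Big)\cdot\prod_{i\ne j}\ \prod_{e=1}^{2^n}\big(1-(x_i/x_j)^e\big)\in\cS .
\]
Let $z\in\SL_n(k)$ have eigenvalues $x^{|k|^i}$, for $0\le i<n$, where $x$ has order $(|k|^n-1)/(|k|-1)$. No proper non-empty subproduct of them equals $1$. Their ratios have order at least $3^{n-1}/n>2^n$. Hence $\Psi(z)\ne0$.

Choose $m$ large enough for \S\S2--4, and so large that all class group characters of the $E_M$ of order dividing $n(n-1)$ come from $E=E_m$. As $\SL_n(k)$ is perfect, we can choose a finite set $\Sigma$ of split places outside $S$, with $\rb(\Fr_w)$ conjugate to $z$, containing:
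\begin{enumerate}[(1)]
\item a place $w_0$ which is a principal prime of $E$ and is inert in $E_\infty$;
\item for each non-trivial class group character $\kappa$ of $E$ of order dividing $n(n-1)$, a place $w_\kappa$ with $\kappa(w_\kappa)\ne1$.
\end{enumerate}
Apply Proposition \ref{prop:seed} and Theorem \ref{thm:ascent}. By \eqref{eq:spectral}, for large $M$ there is an automorphic representation $\pi$ over $F_M$, spherical outside $v$, on which $f^M\varphi$ acts by a unit. All Satake parameters are $p$-adic units. So $\rb_\pi$ is unramified outside $p$, and $\Psi(\rb_\pi(\Fr_{w'}))\ne0$ for every $w'$ above $\Sigma$. Let $\Gamma$ be its image.

The determinant of a constituent of $\rb_\pi$ is a class group character, so it is trivial at the principal prime above $w_0$. By the first factor of $\Psi$, the representation is irreducible. By the second factor, $|\Gamma|>2^n$. This excludes case (b) of \S3.1.

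Suppose that $\Gamma$ is monomial. If its image in $S_n$ were solvable, it would have a non-trivial character of order dividing $n(n-1)$, coming from some $\kappa$. A Frobenius above $w_\kappa$ would then permute the $n$ lines non-trivially, with a cycle of length $l\ge2$. Two of its eigenvalues would differ by an $l$-th root of unity, which $\Psi$ forbids. So the image contains $A_n$, and we are done.

Suppose finally that we are in case (c), and that the simple group $\Gamma_1=\Gamma_0/Z(\Gamma_0)$ does not have $A_r$ as a subquotient. By the classification, $\Gamma_1$ has bounded order or is of Lie type of bounded rank, the bounds depending on $r$. If it has bounded order, or is of Lie type in characteristic other than $p$, the Landazuri--Seitz bounds \cite[\S5.3]{KL} give $|\Gamma|\le n^{O_r(1)}$. This contradicts $|\Gamma|>2^n$. In characteristic $p$, Steinberg's tensor product theorem shows that a simple module of prime dimension is a twist of a restricted module. Its dimension is then bounded in terms of $p$ and $r$, which is again a contradiction for large $n$.

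The last assertion follows, since every finite group embeds in some $A_r$.
\end{proof}

\end{document}
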